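\documentclass{amsart}
\usepackage{geometry}
\usepackage{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\BN}{\mathbb{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem \ref{thm:main}}
\newtheorem*{cormain}{Corollary \ref{cor:main}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

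\title[Virtual embeddings of 3-manifold groups]{On commensurability of 3-manifold groups: virtual embeddability is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether the fundamental group of one compact 3-manifold is commensurable with a subgroup of the fundamental group of another. Either manifold can be fixed in advance, and the second can be taken closed. In particular, closed 3-manifolds have a commensurability invariant which cannot be computed: the property of containing, in some finite cover, a $\pi_1$-injective copy of a finite cover of a fixed manifold. Virtual embeddability is also undecidable for free-by-cyclic groups.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}

Groups with isomorphic subgroups of finite index are called \emph{commensurable}. This relation has a one-sided version. A group $G$ \emph{virtually embeds} in $G'$ if a finite index subgroup of $G$ embeds in $G'$ or, equivalently, if $G$ is commensurable with a subgroup of $G'$. This depends only on the commensurability classes of $G$ and $G'$, and it is the natural preorder on these classes.

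For groups of non-geometric 3-manifolds, commensurability was studied by Neumann \cite{Ne} and by Behrstock and Neumann \cite{BN1,BN2}. Basic examples are the right-angled Artin groups (RAAGs) defined by trees of diameter at least 3, see \cite{Dr}. Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ1} classified those of diameter 4 and found infinitely many commensurability classes. They show that an isomorphism of finite index subgroups induces a map of Bass--Serre trees, label the vertices by the exponents of the powers which it matches, and reduce the relations between the labels to a finite linear system. In \cite{CKZ2} they ask whether such systems decide commensurability. Virtual embeddability is trivial for these groups, since they all embed in one another \cite{KK}.

It is natural to hope that virtual maps between arbitrary 3-manifold groups are also governed by a finite computation. Indeed, algorithms are known for the following problems:
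\begin{itemize}
\item homeomorphism of closed orientable 3-manifolds, see \cite{Ku};
\item the word, conjugacy and membership problems in 3-manifold groups, see \cite{AFW,FW};
\item commensurability of cusped hyperbolic 3-manifolds, which in this class is the same as virtual embeddability, see \cite{GHH,MR};
\item embeddability of a compact 3-manifold in $S^3$, \cite{MSTW};
\item separability of a given surface subgroup of a closed 3-manifold group, \cite{Liu}.
\end{itemize}
In the other direction, the submonoid membership problem \cite{LS} and the solvability of equations \cite{GL} are undecidable in some 3-manifold groups. These are questions about elements of a fixed group. Undecidable questions about finite covers were found by Bridson and Wilton \cite{BW} for non-positively curved square complexes.

Here we show that virtual embeddability is undecidable already for 3-manifolds. The manifolds to be embedded are glued from arithmetic hyperbolic pieces. This is the case left aside by the quasi-isometric classification in \cite{BN2}.

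\subsection{Main results}

Manifolds are given to algorithms by triangulations. We call a 3-manifold \emph{admissible} if it is compact, connected, orientable and irreducible, its boundary is empty or consists of incompressible tori, its JSJ decomposition is non-trivial, and all its JSJ pieces are hyperbolic.

\begin{thmmain}[Undecidability of virtual embeddability] \
\begin{enumerate}
\item There is an admissible manifold $M$ such that no algorithm decides, given a closed admissible manifold $N$, whether $\pi_1(M)$ virtually embeds in $\pi_1(N)$.
\item There is a closed admissible manifold $N$ such that no algorithm decides, given an admissible manifold $M$, whether $\pi_1(M)$ virtually embeds in $\pi_1(N)$.
\end{enumerate}
Both statements also hold for the question whether some finite cover of $M$ has a $\pi_1$-injective embedding in some finite cover of $N$.
\end{thmmain}

The groups involved are toral relatively hyperbolic, so isomorphism between them is decidable \cite{DG}. We obtain the following consequences.

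\begin{cormain} \
\begin{enumerate}
\item Let $M$ be the manifold constructed for Theorem \ref{thm:main}(1). For those $N$ in whose group $\pi_1(M)$ virtually embeds, the least index of a subgroup of $\pi_1(M)$ which embeds in $\pi_1(N)$ is not bounded by any computable function of the number of tetrahedra of $N$.
\item There is a free-by-cyclic group $G$ such that no algorithm decides, given an automorphism $\Phi$ of a free group $F$ of finite rank, whether $G$ virtually embeds in $F\rtimes_\Phi\BZ$.
\item No algorithm decides, given two compact 3-manifolds, whether the fundamental group of each virtually embeds in that of the other.
\end{enumerate}
\end{cormain}

Our manifolds $M$ have non-empty boundary, so their groups embed in the groups of the closed manifolds $N$ with infinite index. We do not settle whether commensurability itself is decidable for 3-manifold groups.

\subsection{Strategy of the proof}

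We follow the plan of \cite{CKZ1}: we label the Bass--Serre tree, find the relations which the labels must satisfy, and then build finite covers from a solution of these relations. The difference is that our labels behave like the counters of a machine.

The pieces of $M$, and the relevant pieces of $N$, cover one congruence manifold $X$ defined over $\BQ(\sqrt{-1})$. By Mostow--Prasad rigidity, a virtual embedding is given on each vertex group by a matrix $g$ with coprime entries in $\BZ[\sqrt{-1}]$. The labels of the vertex are the valuations of $\det g$ at a few Gaussian primes $\lambda$. Since $X$ is arithmetic, they can be arbitrarily large.

Two mechanisms act on the labels. First, the tori are glued by Euclidean rotations which are products of powers of the numbers $\ov\lambda/\lambda$. Hence crossing a torus adds a prescribed vector to the labels. Secondly, each piece of $M$ has two families of glued cusps, and $g$ must send both to glued cusps of $N$. This forces the label at $\lambda$ to vanish exactly when the two images are distinct modulo $\lambda$, see Lemma \ref{lem:test}. Thus we can add constants to the labels and test them for zero. In Section \ref{sec:nec} we deduce that every virtual embedding gives a periodic computation of a counter machine encoded by $N$.

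In Section \ref{sec:char} we turn a periodic computation into a virtual embedding. The tools for this are Wise's cusp covering theorem and a count in the style of Leighton \cite{Le}. We then reduce the halting problem to the existence of a periodic computation.

\section{Basics on hyperbolic pieces}\label{sec:prelim}

By a \emph{piece} we mean a compact connected orientable 3-manifold with non-empty boundary whose interior is complete hyperbolic of finite volume. The boundary tori lie at infinity, so finite coverings between interiors extend to pieces. A connected orientable manifold obtained from finitely many pieces by gluing at least one pair of boundary tori is admissible, and the glued tori are its JSJ tori.

We begin with a standard lemma and two quoted results.

\begin{lemma}\label{lem:rigid}
Let $\Delta<\PSL_2(\BC)$ be the fundamental group of a piece.
\begin{enumerate}
\item If $\Delta$ acts on a tree without inversions and with abelian edge stabilisers, then it fixes a vertex.
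\item Every discrete faithful representation $\Delta\to\PSL_2(\BC)$ is conjugation by an isometry of $\BH^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
An action without a fixed vertex gives an essential surface in the piece whose group lies in an edge stabiliser \cite[Proposition 2.3.1]{CS}. A piece has no essential spheres, discs, annuli or tori, so (1) follows.

For (2), take an irreducible compact core \cite{Sc} of the quotient of $\BH^3$ by the image. Its Euler characteristic is $\chi(\Delta)=0$, so its boundary consists of tori. They are incompressible because $\Delta$ is not cyclic, and therefore they cut off cusps. Hence the image is a lattice and Mostow--Prasad rigidity applies.
\end{proof}

The next statement was conjectured in \cite{BN2} and proved by Wise \cite{Wi}; see \cite[Theorem 7.8]{BDL} for this formulation. Regularity can be added by passing to the normal core, which does not change the covers of the tori.

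\begin{theorem}[Cusp covering theorem]\label{thm:ccc}
Let $V$ be a piece with boundary tori $T_1,\dots,T_l$. There are finite index subgroups $\Lambda_j^\circ\le\pi_1(T_j)$ with the following property. For any finite index subgroups $\Lambda_j\le\Lambda_j^\circ$, there is a finite regular cover of $V$ in which every boundary torus over $T_j$ is the cover corresponding to $\Lambda_j$.
\end{theorem}

A \emph{finite semi-cover} of an admissible manifold $N$ is a local embedding $Y\to N$ of a compact 3-manifold which restricts, on each component of $\partial Y$, to a covering of a JSJ torus or of a boundary torus of $N$.

\begin{theorem}[{\cite[Lemma 6.2]{Liu}, see also \cite[Section 2.2]{Sun}}]\label{thm:semi}
A connected finite semi-cover $Y\to N$ is $\pi_1$-injective and lifts to an embedding of $Y$ in a finite cover of $N$.
\end{theorem}

\subsection*{A congruence manifold}

Let $K=\BQ(\sqrt{-1})$ and $\OO=\BZ[\sqrt{-1}]$. Fix five distinct rational primes $p_0,\dots,p_4$ congruent to $1$ modulo $4$. In Section \ref{sec:undec} we will require $p_0$ to exceed an absolute constant. Write $p_i=\lambda_i\ov\lambda_i$ in $\OO$, let $\nu_i$ be the $\lambda_i$-adic valuation of $K$, and put
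$$
n=p_0p_1p_2p_3p_4,\qquad k=\prod_{i=0}^4(p_i-1),\qquad \theta_i=(\ov\lambda_i/\lambda_i)^k .
$$
Thus $\nu_i(n)=1$, $|\theta_i|=1$, $\nu_i(\theta_i)=-k$, and $\nu_i(\theta_l)=0$ for $l\ne i$.

Let $\Gamma$ be the kernel of the surjection $\SL_2(\OO)\to\SL_2(\OO/n)$. It is torsion-free, and we regard it as a lattice in $\PSL_2(\BC)$. It is commensurated by $\GL_2(K)$, and its set of parabolic fixed points is $\BP^1(K)$, see \cite{MR}. Let $X$ be the piece with interior $\Gamma\backslash\BH^3$.

For $0\ne w\in K^2$ and $s\in K$, let $u_w(s)$ be the unipotent map $x\mapsto x+s\det(w,x)\,w$. For $g\in\GL_2(K)$ and $c\in K^\times$ we have
\begin{equation}\label{eq:conj}
g\,u_w(s)\,g^{-1}=u_{gw}(s/\det g),\qquad u_{cw}(s)=u_w(c^2s).
\end{equation}

A vector of $\OO^2$ is \emph{primitive} if its coordinates are coprime. A \emph{port} is the set $[w]$ of all primitive vectors congruent modulo $n$ to a given primitive vector $w$. We write $e_1,e_2$ for the standard basis.

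The group $\SL_2(\OO)$ is transitive on primitive vectors, and the four units of $\OO$ are distinct modulo every prime dividing $n$. By reducing to $w=e_1$, one obtains the usual description of the cusps of $\Gamma$. The ports are the $\Gamma$-orbits of primitive vectors, a line contains at most one vector of a given port, and for primitive $w$ the stabiliser of the line $Kw$ in $\Gamma$ is $u_w(n\OO)$.

Therefore a port $P$ determines a boundary torus of $X$, and two ports determine the same torus exactly when they differ by a unit. Moreover, $P$ identifies the fundamental group of its torus with $n\OO$, by $u_w(s)\mapsto s$ for $w\in P$. By \eqref{eq:conj}, this does not depend on $w$. If a boundary torus of a finite cover of $X$ lies over this torus, we say that it lies \emph{over $P$}. Its fundamental group is then a finite index subgroup of $n\OO$, which we call its \emph{lattice}.

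\begin{defn}[Diagram and realisation]
A \emph{diagram} is a finite connected directed graph with at least one edge, loops and multiple edges allowed, with the following data. Each edge $e$ has a port $P^-(e)$ at its initial end, a port $P^+(e)$ at its terminal end, and a \emph{multiplier} $\rho(e)\in K$ with $|\rho(e)|=1$. At each vertex, the ports of the different edge ends must determine different tori of $X$.

A \emph{realisation} of the diagram is a connected orientable manifold obtained as follows. For each vertex $q$, choose a finite regular cover $X_q\to X$ and take finitely many copies of it, at least one. These are the pieces of \emph{type} $q$. For each edge $e$ from $q$ to $q'$, choose a bijection between the tori over $P^-(e)$ in the pieces of type $q$ and the tori over $P^+(e)$ in the pieces of type $q'$. Glue each torus of the first set to its partner by a homeomorphism which acts on lattices as multiplication by $\rho(e)$. The resulting JSJ tori have \emph{type} $e$.
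\end{defn}

Graphs with rational gluing data, and their realisation by means of cusp coverings, are due to Behrstock and Neumann \cite{BN2}. We include the short argument for our case.

\begin{lemma}\label{lem:real}
Every diagram has a realisation, and one can be computed from the diagram.
\end{lemma}
\begin{proof}
Let $b$ be a sufficiently divisible positive integer. By Theorem \ref{thm:ccc}, we can choose $X_q$ so that its tori over $P^-(e)$ have lattice $b\OO$ for each edge $e$ leaving $q$, and its tori over $P^+(e)$ have lattice $b\rho(e)\OO$ for each edge $e$ entering $q$. Since $|\rho(e)|=1$, all these lattices have the same index $I$ in $n\OO$.

Let $E$ be a common multiple of the degrees of the covers $X_q\to X$, and take $E/\deg X_q$ copies of $X_q$. For each edge, both sets of tori to be matched have $E/I$ elements, so we can glue. A component of the result contains pieces of all types, because the diagram is connected. If it is non-orientable, pass to the orientation double cover, to which every piece lifts.

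Since $n$ is fixed, a triangulation of $X$ with the peripheral identifications given by the ports is a fixed finite amount of data. We can enumerate the finite regular covers of $X$ and compute their lattices, so suitable $b$ and $X_q$ are found by search. The same is true of piecewise linear gluing maps with prescribed action on lattices.
\end{proof}

For a realisation $R$, let $\widehat R$ be a closed admissible manifold obtained by attaching a figure-eight knot exterior to each boundary torus of $R$, in any way. We call the new pieces \emph{caps}.

\section{Necessary conditions for virtual embeddability}\label{sec:nec}

\subsection{Counter machines and their diagrams}

We write $\BN=\{0,1,2,\dots\}$. Our machines have four counters, the last of which is driven by an external clock of period $m$.

\begin{defn}[Machine and $m$-cycle]\label{defn:machine}
A \emph{machine} $\CA$ is a finite connected directed graph with at least one edge and with fewer than $p_0$ edge ends at each vertex. Each edge $\tau$ has a \emph{guard} $Z(\tau)\subseteq\{1,2,3,4\}$ and an \emph{increment} $a(\tau)\in\BZ^4$. The vertices are called \emph{states}.

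Let $m\ge1$. For $j\in\BZ/m$ put $d_j=1$ if $j\ne0$, and put $d_0=1-m$. A \emph{configuration} is a triple $(j,q,c)$, where $j\in\BZ/m$, $q$ is a state and $c\in\BN^4$. An edge $\tau$ from $q$ to $q'$ defines a \emph{step} from the configuration $(j,q,c)$ to the configuration $(j+1,q',c')$ if
\begin{equation}\label{eq:step}
Z(\tau)=\{i\mid c_i=0\}\qquad\text{and}\qquad c'=c+a(\tau)-(0,0,0,d_j).
\end{equation}
An \emph{$m$-cycle} is a non-empty finite sequence of consecutive steps which ends in the configuration where it starts.
\end{defn}

\begin{defn}[The diagrams $C_m$ and $D(\CA)$]\label{defn:diagrams}
The diagram $C_m$ has vertex set $\BZ/m$ and an edge $f_j$ from $j$ to $j+1$ for every $j$, with
$$
P^+(f_j)=[e_1],\qquad P^-(f_j)=[e_2],\qquad \rho(f_j)=\theta_0\,\theta_4^{d_j}.
$$
The diagram $D(\CA)$ has the same graph as $\CA$ and multipliers $\rho(\tau)=\theta_0\prod_{i=1}^4\theta_i^{a_i(\tau)}$. Its ports are defined by the following congruences.
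\begin{itemize}
\item Modulo $\ov\lambda_0,\dots,\ov\lambda_4$, every port is $e_1$.
\item Modulo $\lambda_0$, every port is a non-zero multiple of $e_1$, and different edge ends at a vertex receive different multiples.
\item Modulo $\lambda_i$, $1\le i\le4$, the port $P^+(\tau)$ is $e_1$. The port $P^-(\tau)$ is $e_2$ if $i\in Z(\tau)$, and is $e_1$ otherwise.
\end{itemize}
\end{defn}

These ports exist by the Chinese remainder theorem and the surjectivity of $\SL_2(\OO)\to\SL_2(\OO/n)$. By the first two conditions, the ports of different edge ends at a vertex do not differ by a unit. So $D(\CA)$ is a diagram.

For the rest of this section, $M$ is a realisation of $C_m$, $R$ is a realisation of $D(\CA)$, and $N$ is either $R$ or $\widehat R$. We put $G=\pi_1(M)$ and $G'=\pi_1(N)$, and we assume that
$$
\varphi\colon H\to G'
$$
is an injective homomorphism defined on a finite index subgroup $H\le G$.

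\subsection{The induced map of Bass--Serre trees}

Let $\CT$ and $\CT'$ be the Bass--Serre trees of the JSJ decompositions of $M$ and $N$. Subscripts denote stabilisers. Vertices and edges inherit types, and edges inherit directions, except for the caps and the edges adjacent to them.

For a vertex $x$ of $\CT$, the covering map from its piece to $X$ gives an embedding $\iota_x\colon G_x\to\Gamma$, well defined up to conjugation in $\Gamma$. We call it a \emph{chart}. The edges entering $x$ correspond bijectively to the vectors $w\in[e_1]$, and the edges leaving $x$ to the vectors $w\in[e_2]$. If an edge $f$ corresponds to $w$, we define an injective homomorphism $s_{f,x}\colon G_f\to K$ by $\iota_x(h)=u_w(s_{f,x}(h))$. It does not depend on the chart. If $f$ goes from $x$ to $y$ and its type has multiplier $\rho$, then
\begin{equation}\label{eq:cross}
s_{f,y}=\rho\, s_{f,x}.
\end{equation}
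We use the same notation for the typed vertices and edges of $\CT'$, with the ports of $D(\CA)$.

\begin{lemma}\label{lem:tree}
For each vertex $x$ of $\CT$, the group $\varphi(H_x)$ fixes a unique vertex $x'$ of $\CT'$, and $x'$ is not a cap. The map $x\mapsto x'$ is $\varphi$-equivariant and takes each edge $f$ to an edge $f'$. There are matrices $g_x\in\GL_2(K)$ such that the maps $\iota_{x'}\varphi\,\iota_x^{-1}$ either have the form $h\mapsto g_xhg_x^{-1}$ for all $x$, or have the form $h\mapsto g_x\ov hg_x^{-1}$ for all $x$.
\end{lemma}
\begin{proof}
The group $H_x$ is the fundamental group of a piece. By Lemma \ref{lem:rigid}(1) its image fixes a vertex $x'$, which is unique because $H_x$ is non-abelian. Uniqueness gives equivariance. By Lemma \ref{lem:rigid}(2), the map $H_x\to G'_{x'}$ is conjugation by an isometry, so its image has finite index. The cusp lattice of the figure-eight knot is similar to a lattice in $\BQ(\sqrt{-3})$, and no such lattice is similar to a lattice in $K$. Hence $x'$ is not a cap.

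In charts, the isometry preserves the set $\BP^1(K)$ of parabolic fixed points. So it is given by a matrix $g_x\in\GL_2(K)$, possibly preceded by complex conjugation.

Let $f$ join $x$ and $y$. If $x'=y'$, then $\varphi(H_x)$ and $\varphi(H_y)$ have finite index in the same group. Then the abelian group $H_f=H_x\cap H_y$ has finite index in $H_x$, which is absurd. So $x'\ne y'$, and $\varphi(H_f)\cong\BZ^2$ fixes the path between them. Stabilisers of different edges at a vertex of $\CT'$ intersect trivially, so this path is a single edge $f'$.

By \eqref{eq:conj}, the function $s_{f',x'}\circ\varphi$ on $H_f$ is a constant multiple of $s_{f,x}$ if the first form holds at $x$, and of $\ov{s_{f,x}}$ if the second form holds. These cases exclude each other, since $s_{f,x}(H_f)$ is a lattice in $\BC$. By \eqref{eq:cross}, applied in both trees, the same case occurs at $x$ and at $y$. As $\CT$ is connected, this proves the last claim.
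\end{proof}

We may assume that the first form holds. Indeed, let $S$ be the matrix which swaps $e_1$ and $e_2$, and let $\kappa(h)=S\ov hS^{-1}$. This automorphism of $\Gamma$ is induced by an isometry of $X$, and
$$
\kappa(u_w(s))=u_{S\ov w}(-\ov s).
$$
Compose the covering maps of all pieces of $M$ with this isometry. The ports $[e_1]$ and $[e_2]$ are exchanged, so all edges are reversed. A reversed edge has multiplier $\ov\rho^{\,-1}=\rho$. Since $d_{-j}=d_j$, renaming the type $j$ as $1-j$ exhibits $M$ again as a realisation of $C_m$. Its charts are now $\kappa\iota_x$, so the two forms in Lemma \ref{lem:tree} have been interchanged.

\subsection{Relations between the labels}

\begin{defn}[Labels of a vertex]
Rescale $g_x$ so that its entries are coprime elements of $\OO$. The \emph{labels} of $x$ are
$$
t_i(x)=\nu_i(\det g_x)\in\BN,\qquad i=0,\dots,4.
$$
\end{defn}

Once the charts are chosen, $g_x$ is unique up to a unit. A change of charts multiplies it on the left and on the right by elements of $\Gamma$. Hence the labels are well defined, and they are constant on $H$-orbits.

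The next lemma is the key step. It shows that $g_x$ rescales all the edge groups at $x$ by factors of the same valuation, and that the ports detect whether this valuation is zero.

\begin{lemma}\label{lem:test}
Let $x$ be a vertex of $\CT$ and let $0\le i\le 4$.
\begin{enumerate}
\item Both columns of $g_x$ are non-zero modulo $\lambda_i$.
\item For every edge $f$ at $x$ and every $1\ne h\in H_f$,
$$
\nu_i\big(s_{f,x}(h)\big)-\nu_i\big(s_{f',x'}(\varphi(h))\big)=t_i(x).
$$
\item Let $e$ enter $x$ and let $f$ leave $x$. Then $t_i(x)=0$ if and only if the ports of $e'$ and $f'$ at $x'$ are linearly independent modulo $\lambda_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $g=g_x$ and $\lambda=\lambda_i$. Each $w\in[e_1]\cup[e_2]$ corresponds to an edge $f$ at $x$. By Lemma \ref{lem:tree}, neither end of $f'$ is a cap. So $f'$ corresponds at $x'$ to a vector $w'$ in a port of $D(\CA)$. Since $\varphi(H_f)\le G'_{f'}$, we have
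\begin{equation}\label{eq:line}
gw=cw'\qquad\text{for some } 0\neq c\in\OO.
\end{equation}
By Definition \ref{defn:diagrams}, the line $Kgw$ therefore reduces to one of the two coordinate points of $\BP^1(\OO/\lambda)$.

Suppose that $ge_1\equiv0$ modulo $\lambda$. Then $v=ge_2$ is non-zero modulo $\lambda$, because the entries of $g$ are coprime. Let $\OO_\lambda$ be the localisation of $\OO$ at $\lambda$, and complete $v$ to a basis $v,v^*$ of $\OO_\lambda^2$. Then $ge_1=\alpha v+\beta v^*$, where $\alpha,\beta\in\lambda\OO_\lambda$ and $\beta\ne0$. For $z\in\OO$, the vector $w=e_1+nze_2$ lies in $[e_1]$, and
$$
gw=(\alpha+nz)v+\beta v^*.
$$
Let $y\in\OO$. Since $\nu_i(n)=1$, we have $(y\beta-\alpha)/n\in\OO_\lambda$. So we can choose $z\in\OO$ with $\alpha+nz\equiv y\beta$ modulo $\lambda\beta\OO_\lambda$. The line $Kgw$ then reduces to the line spanned by $yv+v^*$. As $y$ varies we obtain $p_i>2$ different points of $\BP^1(\OO/\lambda)$, a contradiction. The same argument applies to $ge_2$, and (1) follows.

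Modulo $n$, the vector $gw$ is a column of $g$. So (1) gives $\nu_i(c)=0$ in \eqref{eq:line}. By \eqref{eq:conj},
$$
s_{f',x'}(\varphi(h))=\frac{c^2}{\det g}\,s_{f,x}(h),
$$
which proves (2). Finally, in (3) the two columns of $g$ are, modulo $\lambda$, non-zero multiples of the ports of $e'$ and $f'$. The columns are independent modulo $\lambda$ exactly when $\nu_i(\det g)=0$.
\end{proof}

\begin{corollary}\label{cor:edge}
Let $f$ be an edge of type $f_j$ from $x$ to $y$, and let $\tau$ be the type of $f'$. Put $\varepsilon=1$ if $f'$ is directed from $x'$ to $y'$, and $\varepsilon=-1$ otherwise. Then
\begin{align*}
t_0(y)&=t_0(x)+k(\varepsilon-1),\\
t_i(y)&=t_i(x)+k\,\varepsilon a_i(\tau)\qquad(i=1,2,3),\\
t_4(y)&=t_4(x)+k\,(\varepsilon a_4(\tau)-d_j).
\end{align*}
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:test}(2) at both ends of $f$ to the same element $h$. By \eqref{eq:cross}, we get $t_i(y)-t_i(x)=\nu_i(\rho(f_j))-\varepsilon\,\nu_i(\rho(\tau))$. Now use Definition \ref{defn:diagrams}.
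\end{proof}

\begin{prop}\label{prop:nec}
Suppose that $M$ has $\mu$ pieces and that a finite index subgroup $H\le\pi_1(M)$ embeds in $\pi_1(N)$. Then $\CA$ has an $m$-cycle with at most $\mu\,[\pi_1(M):H]$ steps.
\end{prop}
\begin{proof}
There are at most $\mu\,[G:H]$ orbits of vertices of $\CT$ under $H$, and some edge leaves each vertex. So there is a directed path $x_0,\dots,x_\ell$ with $1\le\ell\le\mu\,[G:H]$ and $x_\ell=hx_0$ for some $h\in H$. Its translates by the powers of $h$ form a directed line $(x_r)_{r\in\BZ}$.

By Corollary \ref{cor:edge}, the label $t_0$ does not increase along this line. It is also periodic, so $\varepsilon=1$ on every edge. Thus the edge from $x'_r$ to $x'_{r+1}$ is positively directed. Let $\tau_r$ be its type. By Lemma \ref{lem:test}(3), for $1\le i\le4$ we have $t_i(x_r)=0$ if and only if $P^+(\tau_{r-1})$ and $P^-(\tau_r)$ are independent modulo $\lambda_i$. By Definition \ref{defn:diagrams}, this means that $i\in Z(\tau_r)$.

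Let $j_r$ be the type of $x_r$, let $q_r$ be the type of $x'_r$, and put $c^{(r)}_i=\lceil t_i(x_r)/k\rceil$ for $1\le i\le 4$. The previous paragraph and Corollary \ref{cor:edge} give the two conditions in \eqref{eq:step}. Hence $\tau_r$ defines a step from $(j_r,q_r,c^{(r)})$ to $(j_{r+1},q_{r+1},c^{(r+1)})$. The configurations for $r=0$ and $r=\ell$ coincide.
\end{proof}

\section{Characterisation of virtual embeddability}\label{sec:char}

\subsection{Construction of finite covers}

We keep the notation $M$, $R$, $N$ and prove the converse of Proposition \ref{prop:nec}. Suppose that $\CA$ has an $m$-cycle. Denote its configurations by $(j_r,q_r,c^{(r)})$ and its edges by $\tau_r$, where $r\in\BZ/\ell$ and $\tau_r$ goes from $q_r$ to $q_{r+1}$. Put $\rho_r=\rho(f_{j_r})$.

\begin{lemma}\label{lem:matrices}
There are matrices $g_r\in\GL_2(K)$, $r\in\BZ/\ell$, with determinants $\delta_r$, such that
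\begin{equation}\label{eq:match}
g_r[e_1]\subseteq P^+(\tau_{r-1}),\qquad g_r[e_2]\subseteq P^-(\tau_r),\qquad
\frac{\rho_r}{\delta_{r+1}}=\frac{\rho(\tau_r)}{\delta_r}.
\end{equation}
\end{lemma}
\begin{proof}
Choose an integer $B$ greater than all the numbers $c^{(r)}_i$, and put
$$
\delta_r=\Big(p_0\prod_{i=1}^4\lambda_i^{\,c^{(r)}_i}\,\ov\lambda_i^{\,B-c^{(r)}_i}\Big)^{k}.
$$
Then $\delta_{r+1}/\delta_r=\prod_{i=1}^4\theta_i^{\,c^{(r)}_i-c^{(r+1)}_i}$. By \eqref{eq:step}, this equals $\rho_r/\rho(\tau_r)$.

Take $v\in P^+(\tau_{r-1})$ and $v^*\in P^-(\tau_r)$. We claim that $\det(v,v^*)\equiv\delta_r$ modulo $n$. If $i\in Z(\tau_r)$, then $c^{(r)}_i=0$. Since $p_i-1$ divides $k$, we get $\delta_r\equiv1\equiv\det(v,v^*)$ modulo $\lambda_i$. Modulo every other prime factor of $n$, both sides vanish. The claim follows because $n$ is square-free in $\OO$.

Choose $\gamma\in\SL_2(\OO)$ with $\gamma e_1=v$. By the claim, $\gamma^{-1}v^*\equiv ze_1+\delta_re_2$ modulo $n$ for some $z\in\OO$. Put
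$$
g_r=\gamma\begin{pmatrix}1&z\\0&\delta_r\end{pmatrix}.
$$
This matrix has determinant $\delta_r$, and its columns are congruent to $v$ and $v^*$ modulo $n$. If $w\in[e_1]$, then $g_rw\equiv v$ modulo $n$, so no prime factor of $n$ divides $g_rw$. No other prime divides it, because $g_r$ is invertible modulo every other prime. Hence $g_rw$ is primitive and lies in $[v]$. In the same way, $g_r[e_2]\subseteq[v^*]$.
\end{proof}

\begin{prop}\label{prop:suff}
If $\CA$ has an $m$-cycle, then some connected finite cover of $M$ is homeomorphic to a finite semi-cover of $N$.
\end{prop}
\begin{proof}
We construct blocks which map both to $M$ and to $R$, match their boundary tori, and glue.

\emph{The blocks.} Let $\Gamma_j$ and $\Gamma'_q$ be the normal subgroups of $\Gamma$ which define the pieces of type $j$ of $M$ and the pieces of type $q$ of $R$. The group $\Gamma_{j_r}\cap g_r^{-1}\Gamma'_{q_r}g_r$ has finite index in $\Gamma$. Let $b$ be a sufficiently divisible positive integer, the same for all $r$. By Theorem \ref{thm:ccc}, this group has a finite index subgroup defining a cover $\alpha_r\colon Y_r\to X$ with the following properties:
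\begin{itemize}
\item every torus over $[e_2]$ has lattice $b\OO$; we call these tori \emph{exits};
\item every torus over $[e_1]$ has lattice $b\rho_{r-1}\OO$; we call these tori \emph{entries}.
\end{itemize}
All these lattices have the same index $I$ in $n\OO$.

The isometry $g_r$ induces a second covering $\beta_r\colon Y_r\to X$. By \eqref{eq:match}, the exits lie over $P^-(\tau_r)$ and the entries lie over $P^+(\tau_{r-1})$ with respect to $\beta_r$. By \eqref{eq:conj}, a loop in an entry or an exit which has coordinate $s$ for $\alpha_r$ has coordinate $s/\delta_r$ for $\beta_r$.

\emph{The matching.} Let $A_r$ be the set of all lifts of $\alpha_r$ to pieces of $M$ of type $j_r$. Let $B_r$ be the set of all lifts of $\beta_r$ to pieces of $R$ of type $q_r$. Both sets are finite and non-empty.

The pieces of a given type are copies of one regular cover of $X$. Its deck group acts simply transitively on the lifts to that cover, and transitively on the tori over a given port. Consequently, for a fixed exit $T$ of $Y_r$, as $(\alpha,\beta)$ runs through $A_r\times B_r$, the pair $(\alpha(T),\beta(T))$ takes every value in the set
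$$
\Omega_r=\{\text{JSJ tori of $M$ of type }f_{j_r}\}\times\{\text{JSJ tori of $R$ of type }\tau_r\}
$$
equally often. The same holds, with the same set $\Omega_r$, for a fixed entry of $Y_{r+1}$ as $(\alpha,\beta)$ runs through $A_{r+1}\times B_{r+1}$.

Let $E$ be a common multiple of the numbers $E_r=|A_r|\,|B_r|\deg\alpha_r$. For every $r$ and every $(\alpha,\beta)\in A_r\times B_r$, take $E/E_r$ copies of $Y_r$ and equip them with the maps $\alpha$ to $M$ and $\beta$ to $R$. The copies of $Y_r$ have $E/I$ exits in total, and the copies of $Y_{r+1}$ have $E/I$ entries in total. Both collections are equidistributed over $\Omega_r$. So we can match them bijectively in such a way that matched tori have the same image in $M$ and the same image in $R$.

\emph{The gluing.} Let an exit $T^-$ of a copy of $Y_r$ be matched with an entry $T^+$ of a copy of $Y_{r+1}$. In the coordinates given by $\alpha_r$ and $\alpha_{r+1}$, consider the isomorphism
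$$
L\colon\pi_1(T^-)=b\OO\longrightarrow b\rho_r\OO=\pi_1(T^+),\qquad L(s)=\rho_rs.
$$
The tori $T^-$ and $T^+$ cover the same JSJ torus of $M$, from opposite sides. Its multiplier is $\rho_r$, so $s$ and $L(s)$ have the same image in its fundamental group. Hence there is an isomorphism $\psi\colon T^-\to T^+$ of covers of this torus which induces $L$.

They also cover the same JSJ torus of $R$, from opposite sides. For $\beta_r$ and $\beta_{r+1}$, the loops $s$ and $L(s)$ have coordinates $s/\delta_r$ and $\rho_rs/\delta_{r+1}$. By \eqref{eq:match}, the second is $\rho(\tau_r)$ times the first. So again the two loops have the same image, and there is an isomorphism $\psi'\colon T^-\to T^+$ of covers of this torus which induces $L$. Homeomorphisms of tori which agree on fundamental groups are isotopic, so $\psi$ and $\psi'$ are isotopic.

Let $Y$ be obtained by gluing all matched pairs by the maps $\psi$, and let $Y'$ be obtained by using the maps $\psi'$. Then $Y$ and $Y'$ are homeomorphic. Every boundary torus of a block which maps to a JSJ torus of $M$ is an entry or an exit. So the maps $\alpha$ combine to a finite covering $Y\to M$. The maps $\beta$ combine to a local embedding $Y'\to R\subseteq N$, under which each component of $\partial Y'$ covers a JSJ torus or a boundary torus of $N$. It remains to pass to a connected component.
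\end{proof}

\begin{theorem}[Criterion for virtual embeddability]\label{thm:crit}
Let $\CA$ be a machine and let $m\ge1$. Let $M$ be a realisation of $C_m$, let $R$ be a realisation of $D(\CA)$, and let $N$ be $R$ or $\widehat R$. The following are equivalent.
\begin{enumerate}
\item The machine $\CA$ has an $m$-cycle.
\item Some finite cover of $M$ has a $\pi_1$-injective embedding in some finite cover of $N$.
\item The group $\pi_1(M)$ virtually embeds in $\pi_1(N)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{prop:suff} and Theorem \ref{thm:semi} show that (1) implies (2). Clearly (2) implies (3), and (3) implies (1) by Proposition \ref{prop:nec}.
\end{proof}

\subsection{Undecidability}\label{sec:undec}

The existence of periodic computations of counter machines is known to be undecidable \cite{BCN}. Since we want to fix one of the two manifolds, we give a direct reduction.

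By Minsky \cite[Chapter 14]{Mi}, there is a program $\CM$ with two counters $c_1,c_2$ and the following properties. It has finitely many states, among them distinct states $\mathsf{start}$ and $\mathsf{halt}$. Every state other than $\mathsf{halt}$ carries one instruction, which is either ``add 1 to $c_i$ and go to $q$'' or ``if $c_i=0$ go to $q$, otherwise subtract 1 from $c_i$ and go to $q'$''. The set
$$
U=\{m\ge1\mid \CM\text{ reaches }\mathsf{halt}\text{ from }\mathsf{start}\text{ with }(c_1,c_2)=(m,0)\}
$$
is not recursive. We discard the states to which no chain of instructions leads from $\mathsf{start}$.

We describe machines by rules. For each state $q$ and each $Z\subseteq\{1,2,3,4\}$ there is exactly one edge leaving $q$ with guard $Z$. It does what the rule at $q$ prescribes when $Z$ is the set of vanishing counters. No rule changes $c_4$, so $a_4(\tau)=0$ for all edges.

The machine $\CU$ has the states of $\CM$ and two more, $\mathsf{wait}$ and $\mathsf{read}$. Its rules are as follows.
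\begin{itemize}
\item At a state of $\CM$ other than $\mathsf{halt}$: carry out the instruction and add 1 to $c_3$.
\item At $\mathsf{halt}$: if $c_1=c_2=c_3=0$, go to $\mathsf{wait}$. Otherwise subtract 1 from each non-zero counter among $c_1,c_2,c_3$ and stay.
\item At $\mathsf{wait}$: add 1 to $c_3$. If $c_4\ne0$, stay. If $c_4=0$, add 1 to $c_1$ and go to $\mathsf{read}$.
\item At $\mathsf{read}$: add 1 to $c_3$. If $c_4\ne0$, add 1 to $c_1$ and stay. If $c_4=0$, go to $\mathsf{start}$.
\end{itemize}
For $m\ge 1$, the machine $\CB_m$ has only the states of $\CM$. It obeys the first two rules, with one change: at $\mathsf{halt}$, if $c_1=c_2=c_3=0$, it adds $m$ to $c_1$ and goes to $\mathsf{start}$.

The graph of $\CB_m$ does not depend on $m$. We choose $p_0$ greater than the number of edge ends at any vertex of this graph or of the graph of $\CU$. Then $\CU$ and all $\CB_m$ are machines in the sense of Definition \ref{defn:machine}.

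\begin{lemma}\label{lem:halt}
For $m\ge1$ the following are equivalent: $m\in U$; the machine $\CB_m$ has a $1$-cycle; the machine $\CU$ has an $m$-cycle. Every $1$-cycle of $\CB_m$ has at least as many steps as the computation of $\CM$ on $(m,0)$.
\end{lemma}
\begin{proof}
Consider a cycle of either machine. Every step from a state other than $\mathsf{halt}$ increases $c_3$, and every step from $\mathsf{halt}$ to itself decreases $c_1+c_2+c_3$. So the cycle visits $\mathsf{halt}$ and also leaves it, which it can only do with $c_1=c_2=c_3=0$.

The machine $\CB_m$ is then at $\mathsf{start}$ with $(c_1,c_2)=(m,0)$, and it follows $\CM$ until it returns to $\mathsf{halt}$. Hence $m\in U$, and the cycle contains the whole computation.

In an $m$-cycle of $\CU$, formula \eqref{eq:step} shows that there is a constant $C\ge0$ such that $c_4=C+m-j$ in every configuration, where $j$ is represented in $\{1,\dots,m\}$. The cycle leaves $\mathsf{wait}$, so $C=0$, and $c_4$ vanishes exactly once in every $m$ steps. Therefore $c_1$ is increased once on leaving $\mathsf{wait}$ and $m-1$ times at $\mathsf{read}$. The machine reaches $\mathsf{start}$ with $(c_1,c_2)=(m,0)$ and later returns to $\mathsf{halt}$. Hence $m\in U$.

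Conversely, let $m\in U$. Run $\CB_m$ with clock period 1, or $\CU$ with clock period $m$, from the configuration $(0,\mathsf{halt},0)$. A next step always exists, and $c_4$ is determined by $j$. By the description above, the run returns infinitely often to $\mathsf{halt}$ with $c_1=c_2=c_3=0$. Since $j$ takes finitely many values, some configuration repeats.
\end{proof}

We can now prove the results stated in the introduction.

\begin{theorem}[Undecidability of virtual embeddability]\label{thm:main} \
\begin{enumerate}
\item There is an admissible manifold $M$ such that no algorithm decides, given a closed admissible manifold $N$, whether $\pi_1(M)$ virtually embeds in $\pi_1(N)$.
\item There is a closed admissible manifold $N$ such that no algorithm decides, given an admissible manifold $M$, whether $\pi_1(M)$ virtually embeds in $\pi_1(N)$.
\end{enumerate}
Both statements also hold for the question whether some finite cover of $M$ has a $\pi_1$-injective embedding in some finite cover of $N$.
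\end{theorem}
\begin{proof}
For (1), fix a realisation $M$ of $C_1$. Given $m$, use Lemma \ref{lem:real} to compute a realisation $R_m$ of $D(\CB_m)$, and put $N=\widehat R_m$. For (2), fix a realisation $R$ of $D(\CU)$ and put $N=\widehat R$. Given $m$, compute a realisation $M$ of $C_m$.

In both cases, by Theorem \ref{thm:crit} and Lemma \ref{lem:halt}, each of the two questions has a positive answer exactly when $m\in U$. The set $U$ is not recursive.
\end{proof}

\begin{corollary}\label{cor:main} \
\begin{enumerate}
\item Let $M$ be the manifold constructed for Theorem \ref{thm:main}(1). For those $N$ in whose group $\pi_1(M)$ virtually embeds, the least index of a subgroup of $\pi_1(M)$ which embeds in $\pi_1(N)$ is not bounded by any computable function of the number of tetrahedra of $N$.
\item There is a free-by-cyclic group $G$ such that no algorithm decides, given an automorphism $\Phi$ of a free group $F$ of finite rank, whether $G$ virtually embeds in $F\rtimes_\Phi\BZ$.
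\item No algorithm decides, given two compact 3-manifolds, whether the fundamental group of each virtually embeds in that of the other.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $M$ and $R_m$ be as in the proof of Theorem \ref{thm:main}(1).

By Proposition \ref{prop:nec} and Lemma \ref{lem:halt}, a computable bound in (1) would give a computable bound on the running time of $\CM$ on $(m,0)$ for $m\in U$. Then $U$ would be recursive.

The manifolds $M$ and $R_m$ have non-empty boundary, since the tori over $[e_1+e_2]$ are not glued. By Przytycki and Wise \cite{PW}, admissible manifolds have finite covers which fibre over the circle. So $\pi_1(M)$ and $\pi_1(R_m)$ have finite index subgroups of the form $F\rtimes_\Phi\BZ$. Let $G$ be such a subgroup of $\pi_1(M)$. One for $\pi_1(R_m)$ can be computed, by enumerating finite index subgroups and Tietze transformations until a presentation of this form appears. By Theorem \ref{thm:crit} with $N=R_m$, the group $G$ virtually embeds in it exactly when $m\in U$. This proves (2).

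For (3), put $A=\pi_1(M)$ and $Q=\pi_1(\widehat R_m)$. The groups $Q*\BZ$ and $Q*A$ are the fundamental groups of $\widehat R_m\#(S^1\times S^2)$ and $\widehat R_m\#M$, and the first embeds in the second. It suffices to show that $Q*A$ virtually embeds in $Q*\BZ$ if and only if $A$ virtually embeds in $Q$.

Suppose that a finite index subgroup $A_0\le A$ embeds in $Q$. We may assume that it is normal. By the Kurosh theorem, the kernel of $Q*A\to A/A_0$ is a finite free product of copies of $Q$, $A_0$ and $\BZ$. It embeds in a free product of copies of $Q$, and hence in $Q*\BZ$. Conversely, if $Q*A$ virtually embeds in $Q*\BZ$, then so does $A$. Finite index subgroups of $A$ are non-cyclic and freely indecomposable, because finite covers of $M$ are irreducible with incompressible boundary. So the image of such a subgroup is conjugate into $Q$.
\end{proof}

\end{document}
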